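\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Reflexive spaces with very few operators]
{Every separable reflexive Banach space is a subspace and a quotient of
reflexive spaces with very few operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

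\begin{abstract}
We prove that every separable reflexive Banach space embeds into a reflexive
space on which every operator is a multiple of the identity plus a compact
operator, and is a quotient of another such space. These spaces can be taken
to have finite dimensional decompositions. If the given space has the
unconditional tree property, they can instead be taken to be subspaces of
reflexive spaces with unconditional bases. In particular, an infinite
dimensional subspace of a space with an unconditional basis can have the
scalar-plus-compact property, and can at the same time contain any prescribed
reflexive space with an unconditional basis.
\end{abstract}

\maketitle

\section{Introduction}

A Banach space with an unconditional basis carries a large supply of
operators. At the opposite extreme are the spaces with \emph{very few
operators}: the infinite dimensional spaces on which every operator is a
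multiple of the identity plus a compact operator. Johnson and Zheng \cite{JZ}
determined the subspaces and the quotients of the reflexive spaces of the
first kind. Both classes consist of the separable reflexive spaces with the
unconditional tree property (UTP), which asks that every normalized weakly
null tree have an unconditional branch. Their theorem leads to two questions
about spaces of the second kind.
\begin{itemize}
\item[(a)] Which Banach spaces are subspaces, and which are quotients, of
reflexive spaces with very few operators?
\item[(b)] Does the UTP force a reflexive space to have any nontrivial
operator? If not, which spaces can sit inside a counterexample?
\end{itemize}
We answer both completely. The answer to (a) is: all separable reflexive
spaces (Theorem~\ref{final1}). As for (b), every separable reflexive space
with the UTP is a subspace, and a quotient, of reflexive spaces which have
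both the UTP and very few operators (Theorem~\ref{final2}).

Let us recall what was known. Gowers and Maurey \cite{GM} constructed a
reflexive space on which every operator is a strictly singular perturbation
of a scalar. Building on work of Argyros and Felouzis \cite{AF}, Argyros and
Raikoftsalis \cite{AR} showed that every separable reflexive space is a
quotient of a reflexive hereditarily indecomposable space, and hence embeds
into a reflexive indecomposable space. The first space with very few operators
is due to Argyros and Haydon \cite{AH}, and it was shown in \cite{AFHORSZ}
that every separable uniformly convex space embeds into such a space. These
are $\mathcal L_\infty$-spaces, so they are not reflexive. Argyros and Haydon
asked whether there is a reflexive example. Argyros and Motakis \cite{AMo}
came close, and an example has very recently been announced in \cite{Ref}. Our
construction does not use that paper. On the side of (b), Argyros and
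Manoussakis \cite{AMa} found a reflexive indecomposable space which is
saturated with unconditional basic sequences, and Manoussakis, Pelczar-Barwacz
and \'Swi\c{e}tek \cite{MPS} found an $\mathcal L_\infty$-space with very few
operators which is saturated in the same way.

To treat all separable reflexive spaces we have to do without power type
estimates, and our only quantitative input is Mazur's theorem. Several
ingredients are borrowed. The norm is defined on a tree, and it exploits the
difference between weakly null sequences and weakly null trees discovered by
Odell and Schlumprecht \cite{OS} and used in the example of \cite{JZ}. It is
closed up by an implicit formula as in \cite{FJ}. The injective coding goes
back to Maurey and Rosenthal \cite{MR} and to \cite{GM}. Vectors are extended
level by level with a small parameter, in the manner of Bourgain and Delbaen
\cite{BD}. For (b) we also need the trace argument of Enflo \cite{E} in the
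form given by Davie \cite{D}. The new device is to place in the dual a
nonlinear family of copies of every block functional. It allows us to work
with arbitrary weakly null sequences, where one usually needs rapidly
increasing ones.

For unexplained notions we refer to \cite{LT}. Operators are bounded and
linear, and FDD stands for finite dimensional decomposition. Scalars are real
until Remark~\ref{complex}.

\section{Main results}

An \emph{interval} is a finite, possibly empty, interval of
$\N=\{1,2,\dots\}$, and $I-s=\{q\in\N:q+s\in I\}$. A \emph{chain} is a finite
or infinite sequence $I_1<I_2<\cdots$ of nonempty intervals. A \emph{set
function} is an increasing nonnegative function on intervals which vanishes at
$\emptyset$. We extend it to half-lines by taking suprema. If $f=(f(q))_q$ is
a sequence of vectors, we call $f(q)$ its component at \emph{level} $q$, and
for $I\subset\N$ we write $If$ for the restriction of $f$ to the levels in $I$.

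We fix a reflexive space $V$ with a bimonotone FDD $(V_q)$, $V_q\ne\{0\}$, and
an infinite dimensional closed subspace $V_0$ of $V$. We also fix a group
$\Sigma$ of sequences of signs, acting level by level. In the
\emph{conditional case} $\Sigma$ consists of the two constant sequences. In
the \emph{unconditional case} $(V_q)$ is assumed to be $1$-unconditional and
$\Sigma$ consists of all sequences of signs. From these data we shall build a
reflexive space $E$ which maps onto $V_0$.

Put $\eps=1/10$. The construction depends on a number $0<\eta<1/10$, which in
the end will be a small absolute constant. We write $A\lesssim B$ if $A\le CB$
for an absolute constant $C$ \emph{which does not depend on $\eta$}. The letter
$C$ in an estimate always denotes such a constant.

\begin{definition}
A family $\cW$ of set functions with values in $[0,1]$ is \emph{null} if it is
compact for pointwise convergence and $w(I_j)\to0$ for every $w\in\cW$ and
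every infinite chain $(I_j)$. The \emph{cells} of a finite set
$G=\{t_1<\dots<t_r\}\subset\N$ are the sets $(t_{k-1},t_k]$, where $t_0=0$,
and $(t_r,\infty)$. We call $G$ \emph{$(\cW,\xi)$-long} if there are convex
weights $a_1,\dots,a_r$ with
\[
\sum_k a_k\,w((t_{k-1},t_k])\le\xi\qquad(w\in\cW).
\]
Let $\cG(\cW,\xi)$ be the family of finite sets which have no $(\cW,\xi)$-long
proper initial segment.
\end{definition}

\begin{lemma}\label{mazur}
Let $\cW$ be null and $\xi>0$. For every infinite chain $(I_j)$ there are
finitely supported convex weights $(a_j)$ with $\sum a_jw(I_j)\le\xi$ for all
$w\in\cW$. Every infinite subset of $\N$ has a $(\cW,\xi)$-long initial
segment, finite supersets of long sets are long, and $\cG(\cW,\xi)$ is compact
in $\{0,1\}^{\N}$.
\end{lemma}

\begin{proof}
The functions $w\mapsto w(I_j)$ form a bounded pointwise null sequence in
$C(\cW)$. This sequence is weakly null, and Mazur's theorem gives the first
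two assertions. The third holds because set functions are increasing. Finally,
having no long proper initial segment is a closed condition on subsets of
$\N$, and no infinite set satisfies it.
\end{proof}

Let $\cW_0$ consist of the functions $I\mapsto\|Iv\|$ with $v\in B_V$ or
$v\in B_{V^*}$. It is null because $V$ is reflexive. Put
$\cG_0=\cG(\cW_0,\eta)$. The weights which witness that a set is
$(\cW_0,\eta)$-long are all at most $\eta$.

\begin{definition}
A finite chain $(I_j)$ with weights $a_j\ge0$ is \emph{thin} if
$\sum a_j\le2$ and, for all $s\ge0$, $w\in\cW_0$ and $G\in\cG_0$,
\[
\sum_j a_jw(I_j-s)\le\eta,\qquad
\sum\{a_j:(I_j-s)\cap G\ne\emptyset\}\le\eta .
\]
A set function $\nu$ is a \emph{gauge} if
\begin{equation}\label{gauge}
\sum_j a_j\nu(I_j)\le\nu(I)
\end{equation}
for every interval $I$ and every thin chain contained in $I$. For a compact
family $\cG$ of finite sets, $\cW[\cG]$ is the family of set functions
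$w\le1$ for which there is $G\in\cG$ such that $w$ satisfies \eqref{gauge}
whenever $I$ lies in a cell of $G$.
\end{definition}

The set functions which occur in the definition of thinness form, together
with $0$, a null family. So every infinite chain carries thin weights with sum
$2$. Thin weights are at most $\eta$. Thinness is preserved when the intervals
are shrunk or shifted to the left, empty ones being dropped. Hence if $\nu$ is
a gauge, so are $\nu(\cdot\cap J)$ and $\nu(\cdot-s)$. Convergent sums of
gauges, measures on $\N$ and members of $\cW_0$ are gauges.

\begin{lemma}\label{gaugelemma}
A bounded gauge tends to $0$ along every infinite chain, and each family
$\cW[\cG]$ is null. Every $w\in\cW[\cG_0]$ is dominated by a gauge which is
bounded by $3$.
\end{lemma}

\begin{proof}
Suppose that a gauge is at least $\theta>0$ along an infinite chain. Taking
the hulls of successive thin subchains of weight $2$, we get an infinite chain
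along which it is at least $2\theta$. Repeating this shows that the gauge is
unbounded. The same argument applies to a member of $\cW[\cG]$ inside the
unbounded cell, and $\cW[\cG]$ is compact because $\cG$ is. Finally, let
$w\in\cW[\cG_0]$, with associated set $G$. Put $\tilde w(I)=w(I)$ if $I$ lies
in a cell of $G$ and $\tilde w(I)=3$ otherwise. An interval which misses $G$
lies in a cell. So $\sum a_j\tilde w(I_j)\le2+3\eta\le3$ for every thin chain,
and $\tilde w$ is a gauge.
\end{proof}

Let $m_1=1$ and $m_c=\eta^{-1}2^cc\,m_{c-1}$ for $c\ge2$. For $c\ge1$ define
recursively
\[
\cW_c=\cW[\cG_0\cup\dots\cup\cG_{c-1}],\qquad
\cG_c=\cG(\cW_c,4^{-c}/m_c).
\]
Every gauge bounded by $1$ belongs to $\cW_1\subset\cW_2\subset\cdots$. A
\emph{unit gauge on $J$} is a gauge $\mu$ with $\mu=\mu(\cdot\cap J)$ and
$\mu(J)=1$. If $(J_i)$ is a finite chain and $\mu_i$ is a unit gauge on $J_i$,
then
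\begin{equation}\label{maxgauge}
\{\max J_i\}_i\in\cG_c\quad\Longrightarrow\quad
\max_i\mu_i\in\cW_{c'}\ \text{ for all }c'>c .
\end{equation}

Given a bimonotone norm $p$ on finitely supported sequences, let $\hat p$ be
the limit of the norms $p_0=p$,
$p_{n+1}(f)=\max\{p_n(f),\sup\sum a_jp_n(I_jf)\}$, where the supremum is over
thin chains. By induction, for every gauge $\nu$,
\begin{equation}\label{minimal}
p(If)\le\nu(I)\text{ for all }I\quad\Longrightarrow\quad
\hat p(If)\le\nu(I)\text{ for all }I .
\end{equation}
Taking $\nu(I)=\sum_{q\in I}p(\{q\}f)$, we see that $\hat p$ is finite and
agrees with $p$ on each single level. It is a bimonotone norm, it satisfies
\begin{equation}\label{implicit}
\hat p(f)=\max\Big\{p(f),\ \sup\sum a_j\hat p(I_jf)\Big\},
\end{equation}
and $I\mapsto\hat p(If)$ is a gauge.

We now define a space $U$ with an FDD $U_q=V_q\oplus\R^{\cT_q}$, where the
$\cT_q$ are finite sets of \emph{nodes}. A \emph{functional} will mean a
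finitely supported sequence $y$ with $y(q)\in U_q^*$. We write $\|y\|_*$ for
the dual norm, and $\tn{y}$ for the norm obtained from $\|\cdot\|_*$ by the
operation $p\mapsto\hat p$. Evaluation at the node $\gamma$ is denoted by
$e_\gamma$. The definition is recursive; we state it first and justify it
afterwards.

\begin{definition}\label{space}
Fix a finite $2^{-q}$-net of the unit ball of $U_q^*$ which contains $0$ and a
nonzero element of norm at most $2^{-q}$. A \emph{label} is a functional
$y\ne0$ with $\tn y\le1$ whose components belong to these nets. Its
\emph{prefixes} are the nonzero functionals $[1,q]y$, which are again labels.
Let $R(y)$ be the smallest interval containing $\{q+1:y(q)\ne0\}$, let
$t(y)=\max R(y)$, and let $w_y$ be the gauge
\[
w_y(I)=\tn{(I-1)y}.
\]

A \emph{history} is a possibly empty sequence $h=(y_1,\dots,y_\ell)$ of labels
with $R(y_1)<\dots<R(y_\ell)$ and $\{t(y_1),\dots,t(y_\ell)\}\in\cG_0$. It is
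\emph{open} if this set is not $(\cW_0,\eta)$-long. Put $t(h)=t(y_\ell)$ and
$t(\emptyset)=0$. The set $\cT_q$ consists of the histories $h$ with $t(h)=q$.
To the open histories we assign \emph{distinct} integers $c(h)\ge2$.

If $h$ is open and $\min R(y)>t(h)$, then $h\cat y$ is a history, and we put
\[
P_hy=\sum_{y'\text{ a prefix of }y}e_{h\cat y'} .
\]
We also put $D_{h,z}y=P_{h\cat z}y-P_hy$ when both terms are defined. The
\emph{test functionals} are the following, where $\sigma,\sigma_j\in\Sigma$,
$I$ is an interval, and denominators are assumed to be nonzero.
\begin{itemize}
\item[(T0)] The finitely supported elements of $B_{V^*}$.
\item[(T1)] $w_y(I)^{-1}\sigma IP_hy$.
\item[(T2)] $\sigma I\sum_{i\le\ell}\tn{y_i}^{-1}P_{(y_1,\dots,y_{i-1})}y_i$,
where $(y_1,\dots,y_\ell)$ is a history.
\item[(T3)] $w_y(I)^{-1}\sum_{j\le n}b_j\sigma_jID_{h,z_j}y$, where
$R(z_1)<\dots<R(z_n)<R(y)$ and, with $c=c(h)$,
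\[
\sum_j|b_j|\le m_c,\qquad \sum_j|b_j|\,w(R(z_j))\le4^{-c}\quad(w\in\cW_c).
\]
\end{itemize}
Let $p(f)$ be the supremum of $|\ip fv|$ over all test functionals $v$. The
space $U$ is the completion of the finitely supported sequences under
$\|f\|=\hat p(f)$.
\end{definition}

The restriction of a test functional to an interval $J$ is a test functional
times a factor in $[0,1]$. For (T1) and (T3) the factor is
$w_y(I\cap J)/w_y(I)$. So all our norms are bimonotone, and they are
$\Sigma$-invariant. Passing to prefixes, we see also that the restriction of a
test functional to $[1,q]$ lies in the absolutely convex hull of the test
functionals whose labels are supported in $[1,q-1]$. This justifies the
recursion. We have $\cT_1=\emptyset$. The labels supported in $[1,q-1]$ are
finite in number and determine $\cT_q$. After assigning new integers $c(h)$ to
the open members of $\cT_q$, we know $p$, $\|\cdot\|$, $\|\cdot\|_*$ and
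$\tn{\cdot}$ on $[1,q]$, and hence the labels supported in $[1,q]$.

We record three simple facts. Histories of length at most one are open. For
the data in (T3) and $w\in\cW_{c(h)}$,
\begin{equation}\label{markov}
\sum\{|b_j|:w(R(z_j))>2^{-c(h)}\}\le2^{-c(h)}\le1/4 .
\end{equation}
Lastly, if $\tn y\le1$ and $y$ vanishes on $[1,a]$, then rounding the
components of $(1-2^{-a})y$ gives a label $x$, vanishing on $[1,a]$, with
$\tn{x-y}\le2^{1-a}$. In doing so we may replace zero components beyond $a$ by
small nonzero ones, and so enlarge $R(x)$.

\begin{lemma}\label{reflexive}
$\|y\|_*\le\tn y\le3\|y\|_*$ for every functional $y$, and $U$ is reflexive.
\end{lemma}

\begin{proof}
If $v$ is a test functional, then $J\mapsto\|Jv\|_*$ is dominated by a member
of $\cW_1$. For (T0), (T1) and (T3) it is even dominated by a gauge bounded by
$1$. For (T2), take $\max_iw_{y_i}(J)/\tn{y_i}$ if $J$ lies in a cell of
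$\{t(y_i)\}_i$, and $1$ otherwise. Thus $\tn v\le3$ by Lemma~\ref{gaugelemma}
and \eqref{minimal}.

Let $M<\infty$ be the supremum of $\tn\cdot$ on the $\|\cdot\|_*$-unit ball of
the functionals supported in $[1,q]$. By \eqref{implicit}, this ball is the
closed convex hull of test functionals and of sums $y=\sum a_jy_j$, where
$(a_j,I_j)$ is thin, $y_j=I_jy_j$ and $\|y_j\|_*\le1$. For such a sum and a
second thin chain $(a_k',I_k')$,
\[
\sum_ka_k'\tn{I_k'y}\le M\sum_{I_j\cap I_k'\ne\emptyset}a_ja_k'\le4\eta M,
\]
because of two intervals which meet, one contains the left endpoint of the
other. Hence $M\le\max\{3,4\eta M\}$, that is, $M\le3$.

If a sequence $f$ has bounded partial sums and $y\in U^*$, then
$I\mapsto\|If\|$ and $I\mapsto\tn{Iy}$ are bounded gauges. By
Lemma~\ref{gaugelemma}, $(U_q)$ is boundedly complete and shrinking.
\end{proof}

\begin{definition}
For a sequence $g\in\prod U_q$, let $Kg$ be the sequence with zero $V$-part
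and with
\[
(Kg)(h\cat y)=\eps\ip{g(q)}{y(q)},\qquad q=t(y)-1 .
\]
Let $E$ be the closed subspace of those $f\in U$ whose $V$-part lies in $V_0$
and which agree with $Kf$ at all nodes of length one. A \emph{source} is an
element of $U$ whose $V$-part lies in $V_0$ and which vanishes at all nodes of
length one.
\end{definition}

With $\sigma'(q)=\sigma(q+1)$ we have
\begin{equation}\label{copy}
\ip{Kg}{\sigma IP_hy}=\eps\ip g{\sigma'(I-1)y},\qquad
\ip f{\sigma P_\emptyset y}=\eps\ip f{\sigma'y}\quad(f\in E).
\end{equation}
So, as a functional on $E$, $P_\emptyset y$ is an exact copy of $\eps y$, and
(T3) says that $P_{h\cat z}y$ is close to $P_hy$ on average over $z$. To
produce elements of $E$ we apply $K$ repeatedly to a source, but we switch it
off on a small set of nodes.

\begin{definition}
Let $\cP_1\supset\cP_2\supset\cdots$ be sets of nodes, called \emph{triggers}.
They generate the set $B$ of those nodes $\gamma$ which have a proper initial
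segment in $\cP_{t(\gamma)}$. The \emph{density} of $B$, with these triggers,
is the supremum over the data in (T3) of
$\sum\{|b_j|:h\cat z_j\in\cP_{t(z_n)}\}$. We call $B$ \emph{sparse} if its
density is at most $1$.
\end{definition}

Density is subadditive under unions, and $B$ contains no node of length one.
For a gauge $\nu$, let $A(\nu)$ be generated by
\[
\cP_q=\{h\cat z:\ \nu(R(z))>2^{-c(h)}\nu((t(h),q])\}.
\]
For a label $z$, let $Y(z)$ be generated by the single trigger $(z)$. Both
sets have density at most $1/4$. This follows from \eqref{markov}, applied to
the normalized restriction of $\nu$ to $(t(h),t(z_n)]$ and to the unit mass at
$t(z)$, respectively.

For any set $B$ of nodes, $1_Bg$ is the sequence which agrees with $g$ on $B$
and is zero elsewhere, including on the $V$-part. We put
\[
L_Bg=Kg-1_BKg,\qquad H_B=\sum_{s\ge0}L_B^s .
\]
Since $L_B$ raises levels by one, $H_B$ is the inverse of $\mathrm{Id}-L_B$ on
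$\prod U_q$. For a gauge $\nu$, let $\|g\|_\nu$ be the least $M\le\infty$ with
$\|Ig\|\le M\nu(I)$ for all $I$. By \eqref{minimal}, to show that
$\|g\|_\nu\le M$ it is enough to check that $|\ip gv|\le M\nu(I)$ for the test
functionals $v$ supported in $I$. For $f\in U$ we shall use the gauge
\[
\nu_f(I)=\sum_{s\ge0}2^{-s}\|(I-s)f\| .
\]
It satisfies $\nu_f\le2\|f\|$, $\nu_f(I-1)\le2\nu_f(I)$ and
$\|f\|_{\nu_f}\le1$, and it vanishes before the support of $f$.

\begin{lemma}\label{extension}
Let $B$ be sparse.
\begin{itemize}
\item[(a)] If $v$ is of type {\rm(T1)} or {\rm(T3)} and is supported in $I$,
then $|\ip{L_Bg}v|\le\eps\|(I-1)g\|$.
\item[(b)] If $g$ is supported on one level, then $\|L_Bg\|\le\eps\|g\|$ and
$\|H_Bg\|\le2\|g\|$.
\item[(c)] If $\nu=\nu_f$ and $B\supset A(\nu)$, then
$\|L_Bg\|_\nu\le\frac12\|g\|_\nu$ and $\|H_Bg\|_\nu\le2\|g\|_\nu$.
\item[(d)] If $g$ is a source and $H_Bg$ has bounded partial sums, then
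$H_Bg\in E$. It agrees with $g$ on $B$ and has the same $V$-part as $g$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $I$ is the interval in the definition of $v$. The nodes
of $P_hy$ which lie in $B$ form an initial segment, so the case (T1) follows
from \eqref{copy}. In $D_{h,z_j}y$, the nodes $h\cat z_j\cat y'$ and
$h\cat y'$ carry the same value of $Kg$, and if the second is in $B$, so is
the first. Their contributions therefore cancel except on an interval of
levels, which is empty unless $h\cat z_j\in\cP_{t(z_n)}$. Now use
\eqref{copy} and sparseness.

(b) On one level, (T2) is dominated by (T1). So (b) follows from (a).

(c) Let $\|g\|_\nu\le1$. By (a), types (T1) and (T3) give at most
$2\eps\nu(I)$. For type (T2), put $R_i=R(y_i)$ and
$c_i=c(y_1,\dots,y_{i-1})$. The $i$th summand contributes at most
$2\eps\nu(I\cap R_i)$. Let $i_0$ be the first index for which $R_i$ meets $I$.
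Let $i_1$, if it exists, be the first index after $i_0$ with
$\nu(I\cap R_i)>2^{-c_i}\nu(I)$. For $q\in I$ we have
$(t(y_{i_1-1}),q]\subset I$. Hence all nodes of later summands whose level is
in $I$ belong to $A(\nu)$, and they contribute nothing. The total is at most
$2\eps(2+\sum2^{-c_i})\nu(I)\le\nu(I)/2$.

(d) The FDD is boundedly complete, and $H_Bg=g+L_BH_Bg$.
\end{proof}

\begin{corollary}\label{onto}
$V_0$ is isomorphic to a quotient of $E$. If $V_0=V$, then $E$ has an FDD.
\end{corollary}

\begin{proof}
Taking the $V$-part is a contraction from $E$ into $V_0$. Each $g\in V_0$ has
the same norm in $U$ as in $V$, by \eqref{minimal}, and it is the $V$-part of
$H_{A(\nu_g)}g\in E$. If $V_0=V$, then
$\Pi_qf=[1,q]f+\sum_{s\ge1}K^s(\{q\}f)$ defines finite rank operators on $E$
with $\Pi_q\Pi_{q'}=\Pi_{\min\{q,q'\}}$. They tend strongly to the identity by
Lemma~\ref{extension}(b) with $B=\emptyset$.
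\end{proof}

Next we introduce the sets on which sources will be erased. Let $h$ be open,
let $J$ be an interval with $\min J>t(h)$, and let $\mu$ be a unit gauge on
$J$. Let $B(h,J,\mu)$ be generated by the following triggers, which do not
depend on $q$: the nodes $h'\cat z$ with
\begin{equation}\label{trigger}
h'\ne h,\qquad w_z(J)>2^{-c(h)}\tn z,\qquad \mu(R(z))>2^{-c(h')} .
\end{equation}
Let $C(h,J)$ be the set of nodes whose last label $y$ satisfies
\[
w_y(J)>2^{-c(h)}\lfloor w_y((t(h),\infty))\rfloor .
\]
Here $\lfloor u\rfloor$ is the largest integer power of $2$ not exceeding $u$,
and $\lfloor0\rfloor=0$. By \eqref{maxgauge} and \eqref{markov}, for a finite
chain $(J_i)$,
\begin{equation}\label{union}
\{\max J_i\}_i\in\cG_0\quad\Longrightarrow\quad
\bigcup_iB(h_i,J_i,\mu_i)\text{ has density at most }1/4 .
\end{equation}

\begin{lemma}\label{cutting}
Let $J_1<\dots<J_r$, $B_i=B(h_i,J_i,\mu_i)$ and $Q_i=B_i\cup C(h_i,J_i)$. Let
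$\nu$ be a gauge which vanishes on $[1,\max J_r]$, and let $g,g_1,\dots,g_r$
have $\|\cdot\|_\nu$-norm at most $1$.
\begin{itemize}
\item[(a)] If $B=\bigcup B_i$ is sparse and $Q=\bigcup Q_i$, then
$\|1_Bg\|_\nu\le2$ and $\|1_Qg\|_\nu\le2$.
\end{itemize}
In {\rm(b)} and {\rm(c)}, suppose that all $h_i$ are equal to $h$, and put
$c=c(h)$.
\begin{itemize}
\item[(b)] For $\xi>0$ there is $\xi'>0$, depending only on $\xi$, $c$ and
$\eta$, with the following property. If $(\lambda_i)$ are convex weights and
$\sum\lambda_iw(J_i)\le\xi'$ for all $w\in\cW_1$, then
$\|\sum\lambda_i1_{Q_i}g\|_\nu\le\xi$.
\item[(c)] If $\{\max J_i\}_i\in\cG_c$ and
$Q_i'=Q_i\setminus\bigcup_{l>i}Q_l$, then
$\|\sum1_{Q_i'}g_i\|_\nu\lesssim c\,m_{c-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $t'=\max J_r$. We need only consider test functionals $v$ of types
(T1)--(T3) which are supported in an interval $I\subset(t',\infty)$, and all
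nodes below are understood to have level greater than $t'$. We write $h'$ for
the history which occurs in (T1) and (T3). A prefix $y'$ of $y$ satisfies
$w_{y'}=w_y(\cdot\cap[1,t(y')])$. The definitions therefore give the
following.
\begin{itemize}
\item[(i)] $B_i$ contains all or none of the nodes of $P_{h'}y$. The set
$C(h_i,J_i)$ contains an initial segment of them, whose levels do not depend
on $h'$.
\item[(ii)] In (T2), each of $B_i$ and $Q_i$ contains all or none of the nodes
of the summands whose labels $y$ have $\min R(y)>t'$. At most one other
summand reaches beyond $t'$.
\item[(iii)] Unless $h'\cat z$ is a trigger for $B_i$, each of $B_i$ and $Q_i$
contains both or neither of the nodes $h'\cat y'$ and $h'\cat z\cat y'$.
\end{itemize}

(a) For types (T1) and (T2), (i) and (ii) show that $1_Qv$ is the sum of at
most two restrictions of $v$ to intervals. For type (T3), let $I'$ be the
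initial segment of $I$ on which the nodes of $P_{h'}y$ lie in $Q$. By (iii),
\[
1_Qv=I'v+w_y(I)^{-1}\sum b_j\sigma_j(I\setminus I')P_{h'\cat z_j}y,
\]
where the sum is over those $j$ for which $h'\cat z_j$ is a trigger. Both terms
have norm at most $1$. The same argument applies to $B$.

(b) Put $t=t(h)$. Call $i$ \emph{visible} from a history if
$w_y(J_i)>2^{-c-1}w_y((t,t'])$ for one of its labels $y$. The maximum, over
the labels of a history, of the functions
$w_y(\cdot\cap(t,t'])/w_y((t,t'])$ belongs to $\cW_1$ (with $0/0=0$). So the
indices visible from a given history have total weight at most
$\zeta=2^{c+1}\xi'$.

If $v$ is of type (T1) or (T2), then $1_{Q_i}v=0$ unless $i$ is visible from
$h'\cat y$ or from $(y_1,\dots,y_\ell)$, respectively. By (a), applied to each
$Q_i$, we get the bound $2\zeta\nu(I)$. For type (T3), the indices visible
from $h'\cat y$ contribute at most the same amount. By (iii), the others
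contribute at most $\nu(I)\sum\lambda_i|b_j|$, summed over the pairs for which
$h'\cat z_j$ is a trigger for $B_i$. This sum is at most $2^{-c(h')}$ by
\eqref{markov}. It is also at most $m_{c(h')}\zeta$, since in such a pair $i$
is visible from $(z_j)$. Finally,
$\sup_{c'}\min\{2^{-c'},m_{c'}\zeta\}\to0$ as $\zeta\to0$.

(c) Put $g'=\sum1_{Q_i'}g_i$. For the node $\gamma$ of $P_{h'}y$ at level $q$,
the set $\{i:\gamma\in Q_i\}$ depends on $q$ only through
$\lfloor w_y((t,q])\rfloor$. With $u=w_y((t,t'])$, this quantity is increasing
and at least $u/2$, and the set no longer changes once it has reached $2^cu$.
So $I$ splits into at most $c+3$ intervals, on each of which $g'$ agrees along
$P_{h'}y$ with a single $g_i$ or with $0$. This gives the bound $(c+3)\nu(I)$
for type (T1) and, by (ii), the bound $(c+4)\nu(I)$ for type (T2).

For type (T3), let $N$ be the set of $j$ for which $h'\cat z_j$ is a trigger
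for some $B_i$. The terms with $j\notin N$ form a test functional, and by
(iii) they contribute at most $(c+3)\nu(I)$. The remaining terms contribute at
most $2(c+3)\nu(I)\sum_{j\in N}|b_j|$. If $c(h')<c$, then
$\sum_{j\in N}|b_j|\le m_{c-1}$. If $c(h')>c$, this sum is at most $1$ by
\eqref{maxgauge} and \eqref{markov}. If $c(h')=c$, then $h'=h$ because the
coding is injective, and $N$ is empty.
\end{proof}

Let $E_a=\{f\in E:[1,a]f=0\}$. For an operator $S$ on $E$ put
\[
\rho_a(S)=\sup\{\|(a,\infty)Sf\|:f\in E_a,\ \|f\|\le1\},\qquad
\rho(S)=\lim_{a\to\infty}\rho_a(S).
\]
Since $E_a$ has finite codimension, $\limsup\|Sf_n\|\le\rho(S)$ for every
weakly null sequence $(f_n)$ in $B_E$. As $E$ is reflexive, $\rho(S)=0$
implies that $S$ is compact.

The next theorem is the heart of the paper, and we begin with an outline of
its proof. Suppose that $\ip{f_n}{x_n}=0$ while $\ip{Sf_n}{x_n}$ stays large.
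We select a history $(x_{n_1},\dots,x_{n_r})$. By (T2), the sum of the copies
of the $x_{n_k}$ along this history is bounded. We would like a convex
combination of the $f_{n_k}$ to be small, but other histories may norm all of
them. So, once $n_k$ is chosen, we erase the later $f_n$ on the other histories
which have noticed $f_{n_k}$. The selected history itself is harmless, because
$\ip{f_n}{x_n}=0$. The danger is that $S$ pairs the erased part of $f_n$ with
the change in the copy of $x_n$, since both depend on $n_k$. This is excluded
by Lemma~\ref{cutting}(c): as $n_k$ varies, the erased parts add up at the
scale $m_{c-1}$, while the changes average out at the much larger scale $m_c$.

\begin{theorem}\label{key}
Let $S$ be an operator on $E$ with $\rho=\rho(S)>0$. Then there is $a$ such
that
\[
|\ip{Sf}y|\lesssim\eta\rho\,\|f\|\,\|y\|_*
\]
whenever $f\in E_a$, $y$ is a functional vanishing on $[1,a]$, and
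$\ip f{\sigma y}=0$ for all $\sigma\in\Sigma$.
\end{theorem}

\begin{proof}
Let $f_n\in E$ and $y_n$ vanish on $[1,n+1]$, with $\|f_n\|=\tn{y_n}=1$ and
$\ip{f_n}{\sigma y_n}=0$ for all $\sigma$, and suppose that
$\ip{Sf_n}{y_n}\to\kappa\ge0$. By Lemma~\ref{reflexive} it is enough to show
that $\kappa\lesssim\eta\rho$.

Put $\nu_n=\nu_{f_n}$. After rounding and passing to a subsequence, we have
labels $x_n$ with $\tn{x_n-y_n}\to0$ and $\tn{x_n}\ge1/2$ such that the
intervals $J_n=R(x_n)$ form a chain, $f_n$ and $\nu_n$ vanish before $J_n$,
and
\begin{equation}\label{tails}
\nu_n(J_n)>0,\qquad\nu_n([\max J_n,\infty))\le\eta,\qquad
\rho_{\min J_1-1}(S)\le2\rho .
\end{equation}
Let $\mu_n=\nu_n(\cdot\cap J_n)/\nu_n(J_n)$, a unit gauge on $J_n$. Limits in
$n$ will be taken along a fixed free ultrafilter $\cU$.

\smallskip
\emph{Step 1: the objects to be selected.}
We shall choose $n_1<n_2<\cdots$ and put $h_k=(x_{n_1},\dots,x_{n_k})$,
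$h_0=\emptyset$. We continue for as long as $h_k$ is open. Write
$\delta_k=2^{-c(h_{k-1})}$, so that $\sum\delta_k\le1$. Let $Y=Y(x_{n_1})$
and, for $k\ge2$,
\[
B_k=B(h_{k-1},J_{n_k},\mu_{n_k}),\qquad Q_k=B_k\cup C(h_{k-1},J_{n_k}).
\]
Put $f_n^0=f_n$. If $k\ge1$, $h_k$ is open and $n>n_k$, put
\begin{gather*}
A_n^k=A(\nu_n)\cup Y\cup B_2\cup\dots\cup B_k,\qquad
g_n=f_n-L_{A_n^1}f_n,\\
g_n^k=g_n-1_{Q_2\cup\dots\cup Q_k}g_n,\qquad f_n^k=H_{A_n^k}g_n^k .
\end{gather*}
In particular $f_n^1=f_n$. The set $A_n^k$ is sparse by \eqref{union}, and
$g_n^k$ is a source. Lemmas~\ref{extension} and~\ref{cutting}(a) give
\begin{equation}\label{bounded}
f_n^k\in E,\qquad\|g_n^k\|_{\nu_n}\lesssim1,\qquad
\|f_n^k\|_{\nu_n}\lesssim1 .
\end{equation}
We keep track of the two numbers
\[
\kappa_k=\lim_n\ip{Sf_n^k}{P_{h_k}x_n},\qquad
\tau_k=\lim_n\max_{\sigma\in\Sigma}|\ip{f_n}{\sigma P_{h_k}x_n}| .
\]
By \eqref{copy}, $\kappa_0=\eps\kappa$ and $\tau_0=0$.

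\smallskip
\emph{Step 2: one selection.}
Suppose that $h=h_{k-1}$ is open, and let $M$ be the set of $j$ for which
$h\cat x_j$ is an open history. We claim that for all but finitely many
$j\in M$ the choice $n_k=j$ gives
\begin{equation}\label{onestep}
|\kappa_k-\kappa_{k-1}|\lesssim\eta\delta_k\rho,\qquad
\tau_k\le\tau_{k-1}+C\eta\delta_k .
\end{equation}
We may assume that $M$ is infinite, and $j$ will run through $M$. Put
$c=c(h)$ and $d_{j,n}=D_{h,x_j}x_n$ for $n>j$. By Lemma~\ref{mazur}, every
infinite subset of $M$ carries weights $b_j\ge0$ with sum $m_c$ which are
allowed in (T3). For them $\|\sum b_j\sigma_jd_{j,n}\|_*\le1$, for all large
$n$ and all $\sigma_j\in\Sigma$. Consequently
\begin{equation}\label{marks}
\begin{split}
\limsup_j\lim_n\max_\sigma|\ip{f_n}{\sigma d_{j,n}}|&\le1/m_c,\\
\limsup_j\lim_n|\ip{Sf_n^{k-1}}{d_{j,n}}|&\lesssim\rho/m_c .
\end{split}
\end{equation}
Since $1/m_c\le\eta\delta_k$, this proves the assertion about $\tau_k$, and
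the whole claim if $k=1$.

Let $k\ge2$. Denote by $B^j$, $Q^j$ and $f_{j,n}$ the objects $B_k$, $Q_k$ and
$f_n^k$ which result from the choice $n_k=j$. Write $L_n$ and $H_n$ for the
operators associated with $A_n^{k-1}$. Then
\[
f_{j,n}=g_n^{k-1}+L_nf_{j,n}-s_{j,n},\qquad\text{where}\quad
s_{j,n}=1_{Q^j}g_n^{k-1}+1_{B^j}L_nf_{j,n}.
\]
Hence $f_{j,n}=f_n^{k-1}-H_ns_{j,n}$. Here $s_{j,n}$ is a source supported in
$Q^j$, and $\|s_{j,n}\|_{\nu_n}\lesssim1$. The difference
$\kappa_k-\kappa_{k-1}$ is the limit in $n$ of
\begin{equation}\label{three}
\ip{Sf_n^{k-1}}{d_{j,n}}-\ip{SH_ns_{j,n}}{P_hx_n}-\ip{SH_ns_{j,n}}{d_{j,n}} .
\end{equation}
The first term was estimated in \eqref{marks}.

If the $u_n$ are sources with $\sup\|u_n\|_{\nu_n}<\infty$ and $(z_n)$ is a
bounded sequence of functionals, then
\begin{equation}\label{weaknull}
\lim_{j\to\infty}\lim_n\ip{SH_n1_{Q^j}u_n}{z_n}=0 .
\end{equation}
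Indeed, by Lemmas~\ref{mazur} and~\ref{cutting}(b), every infinite subset of
$M$ carries convex weights for which $\|\sum\lambda_j1_{Q^j}u_n\|_{\nu_n}$ is
as small as we please, for all large $n$. So the inner limits cannot have a
fixed sign and stay away from $0$ on an infinite set. In particular, the
iterated limit of the second term of \eqref{three} is $0$.

For the third term, suppose that $\lim_n\ip{SH_ns_{j,n}}{d_{j,n}}>\theta>0$
for infinitely many $j$; the opposite sign is treated in the same way. Among
these $j$ we choose $j_1<j_2<\cdots$ so that, for all $i\le l$,
\[
\lim_n\ip{SH_n1_{Q_{i,l}}s_{j_i,n}}{d_{j_i,n}}>\theta,\qquad\text{where}\quad
Q_{i,l}=Q^{j_i}\setminus(Q^{j_{i+1}}\cup\dots\cup Q^{j_l}).
\]
This is possible by \eqref{weaknull}, applied to $u_n=1_{Q_{i,l}}s_{j_i,n}$:
the finitely many strict inequalities for $l$ persist for $l+1$ if $j_{l+1}$
is large. Stop at the first $l$ for which $\{\max J_{j_i}\}_{i\le l}$ is
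$(\cW_c,4^{-c}/m_c)$-long. This set belongs to $\cG_c$, and it provides
weights $b_i\ge0$ with sum $m_c$ which are allowed in (T3). Averaging over
independent signs $\epsilon_i$ and using Lemma~\ref{cutting}(c), we obtain
\[
m_c\theta\le\lim_n\mathbf E\Big\langle
SH_n\sum_i\epsilon_i1_{Q_{i,l}}s_{j_i,n},\ \sum_i\epsilon_ib_id_{j_i,n}
\Big\rangle\lesssim\rho\,c\,m_{c-1}.
\]
Thus $\theta\lesssim\eta2^{-c}\rho$, and \eqref{onestep} is proved.

\smallskip
\emph{Step 3: the selected history.}
Put $F_k=f_{n_k}^{k-1}$ and $v_k=P_{h_{k-1}}x_{n_k}$. We choose $n_k$ outside
the finite exceptional set of Step 2 and so that
\begin{gather*}
|\ip{SF_k}{v_k}-\kappa_{k-1}|\le\eta\rho,\qquad
\max_\sigma|\ip{f_{n_k}}{\sigma v_k}|\le\tau_{k-1}+\eta,\\
\sum_{l<k}\big(|\ip{SF_k}{v_l}|+|\ip{SF_l}{v_k}|\big)\le2^{-k}\eta\rho .
\end{gather*}
Each condition holds on a member of $\cU$. For the last one, note that
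$(f_n^{k-1})_n$ and $(P_{h_{k-1}}x_n)_n$ are weakly null. By
Lemma~\ref{mazur} we reach a history $h_r$ which is not open. From now on we
write $J_k$, $\mu_k$ for $J_{n_k}$, $\mu_{n_k}$, and $t_k=\max J_k$. Let
$a_1,\dots,a_r\le\eta$ witness that $\{t_1,\dots,t_r\}$ is
$(\cW_0,\eta)$-long, and put
\[
F=\sum_{k=2}^ra_kF_k\in E,\qquad \bar v=\sum_{k=1}^r\tn{x_{n_k}}^{-1}v_k .
\]
Then $\bar v$ is of type (T2). Summing \eqref{onestep} and using
\eqref{tails}, we get
\[
(1-\eta)\eps\kappa-C\eta\rho\le\ip{SF}{\bar v}\le2\rho\|F\| .
\]
It remains to prove that $\|F\|\lesssim\eta$.

For $k\ge2$ put $G_k=g_{n_k}^{k-1}$ and $A_k=A_{n_k}^{k-1}$, so that
$F_k=G_k+L_{A_k}F_k$. Then $G_k$ vanishes on $Q_l$, and $F_k$ vanishes on
$B_l$, for $2\le l<k$. The nodes of $v_k$ lie in $Y$. They lie in none of
these $Q_l$: the only one of their labels which sees $J_l$ is $x_{n_l}$, which
is not the last label, and $h_{l-1}\cat x_{n_l}$ is excluded by the first
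condition in \eqref{trigger}. So $F_k$ agrees with $f_{n_k}$ at these nodes,
and
\begin{equation}\label{own}
|\ip{F_k}{\sigma v_k}|\lesssim\eta\qquad(\sigma\in\Sigma,\ k\ge2).
\end{equation}

\smallskip
\emph{Step 4: the norm of $F$.}
Let
\[
\Phi=\sum_{k=2}^ra_kJ_kF_k,\qquad
\Phi^-=\sum_{k=2}^ra_k(J_k\setminus\{t_k\})F_k,\qquad
\omega(I)=\|(I-1)\Phi^-\| .
\]
By \eqref{tails} and \eqref{bounded}, both $\Phi$ and $\Phi^-$ are within
$C\eta$ of $F$. Moreover,
\begin{equation}\label{column}
\|J\Phi\|+\|a_kJG_k\|\lesssim\eta\,\mu_k(J)\qquad\text{for intervals }
J\subset J_k .
\end{equation}
We show that every test functional $v$ supported in an interval $I$ satisfies
\begin{equation}\label{goal}
|\ip\Phi v|\le C\eta+2\eps\,\omega(I).
\end{equation}
For type (T0) we have
$|\ip\Phi v|\lesssim\sum a_k\|J_kv\|_{V^*}\le\eta$ by the choice of $(a_k)$.

Let $v$ be of type (T1) or (T3), with last label $y$. We prove that
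\begin{equation}\label{row}
|\ip\Phi v|\le C\eta+\eps\,\omega(I).
\end{equation}
We may assume that $I\subset R(y)$ and that $I$ is the interval in the
definition of $v$. Let $k_0\ge2$ be the first index for which $J_k$ meets $I$.
The levels in $J_{k_0}$ contribute at most $C\eta$ by \eqref{column}. For
$k>k_0$ we split $F_k$ into $L_{A_k}F_k$ and $G_k$.

If $k>k_0$, then $J_k$ lies after $R(z)$ for every label $z$ which precedes
the last one in a node of $v$. So such a label yields no trigger for
$A(\nu_{n_k})$ or for $B_k$. Hence, on the nodes of $v$, all the sets $A_k$
with $k>k_0$ coincide with the sparse set
$B=Y\cup B_2\cup\dots\cup B_{k_0}$. At those nodes of $v$ which lie beyond
$t_{k_0}$, the sum $\sum_{k>k_0}a_kJ_kL_{A_k}F_k$ is therefore equal to
$L_B\Phi^-$. By Lemma~\ref{extension}(a) it contributes at most
$\eps\omega(I)$.

Let $k_1$, if it exists, be the first index after $k_0$ with
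$w_y(I\cap J_k)>\delta_kw_y(I)$. For the indices after $k_0$ and before $k_1$
we have $\|J_kv\|_*\le\delta_k$. So by \eqref{column} the terms $a_kJ_kG_k$ up
to and including $k_1$ contribute at most $C\eta$. If $q\in I$ and
$q>t_{k_1}$, then $(t_{k_1-1},q]\subset I$. Hence the nodes of $v$ beyond
$t_{k_1}$ lie in $C(h_{k_1-1},J_{k_1})$, where the later $G_k$ vanish. This
proves \eqref{row}.

Now let $v$ be of type (T2), with history $(y_1,\dots,y_\ell)$. Put
$R_i=R(y_i)$ and $c_i=c(y_1,\dots,y_{i-1})$. Let $s\ge0$ be the largest index
with $(y_1,\dots,y_s)=h_s$. The first $s$ summands contribute at most $C\eta$:
use \eqref{own} for those with $R_i\subset I$, and \eqref{column} for the at
most two which are cut by $I$. Summand $s+1$ is covered by \eqref{row}.

The remaining contribution comes from the nonempty intervals
$I\cap R_i\cap J_k$ with $i\ge s+2$ and $k\ge2$, which we order from left to
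right. Call such a pair $(i,k)$ \emph{heavy} if
\[
w_{y_i}(J_k)>\delta_k\tn{y_i}\quad\text{and}\quad\mu_k(R_i)>2^{-c_i}.
\]
If the first inequality fails, the pair contributes at most $C\eta\delta_k$ by
\eqref{column}. In that case $R_i\not\subset J_k$, so there are at most two
such pairs for each $k$. If the second inequality fails, the pair contributes
at most $C\eta2^{-c_i}$. In that case $J_k\not\subset R_i$, so there are at
most two such pairs for each $i$. Thus the pairs before the first heavy one,
or all pairs if none is heavy, contribute at most $C\eta$.

Let $(i,k)$ be the first heavy pair. The levels from the beginning of its
interval up to $t^*=\max\{t(y_i),t_k\}$ lie all in $R_i$ or all in $J_k$. They
contribute at most $C\eta+\eps\omega(I)$, by \eqref{row} or \eqref{column}. If
$k=r$, then $\Phi$ vanishes beyond $t^*$. Otherwise, since $i\ge s+2$, we have
$(y_1,\dots,y_{i-1})\ne h_{k-1}$, and so $(y_1,\dots,y_i)$ is a trigger for
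$B_k$. All nodes of $v$ beyond $t^*$ then lie in $B_k$, where $F_{k'}$
vanishes for $k'>k$. This proves \eqref{goal}.

Define $w\in\cW_1$ by $w(I)=\max_k\mu_k(I)$ if $I$ lies in a cell of
$\{t_1,\dots,t_r\}$, and $w(I)=1$ otherwise. By \eqref{column} and
\eqref{goal}, $p(I\Phi)\le C\eta\,w(I)+2\eps\omega(I)$ for all $I$. Since
$\omega$ is a gauge, Lemma~\ref{gaugelemma} and \eqref{minimal} yield
$\|\Phi\|\le3C\eta+2\eps\|\Phi^-\|$. As $2\eps=1/5$ and
$\|\Phi-\Phi^-\|\lesssim\eta$, we conclude that $\|\Phi\|\lesssim\eta$, and so
$\|F\|\lesssim\eta$.
\end{proof}

Some linear algebra removes the orthogonality assumption.

\begin{lemma}\label{twobytwo}
Let $S$, $\rho$ and $a$ be as in Theorem~\ref{key}. Let $f,u\in E_a$, and let
$y,\alpha$ be functionals vanishing on $[1,a]$. Suppose that all four have
norm at most $4$ and that $\ip u\alpha=1$. In the unconditional case, suppose
also that $y$ and $\alpha$ are supported on one and the same level. Then
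\[
|\ip{Sf}y-\ip{Su}\alpha\ip fy|\lesssim\eta\rho .
\]
\end{lemma}

\begin{proof}
Let $\Psi(f,y)$ be the bilinear expression on the left, so that
$\Psi(u,\alpha)=0$. Put $f'=f-\ip f\alpha u$ and $y'=y-\ip uy\alpha$.
Theorem~\ref{key} applies to each of the pairs
\[
(f',\alpha),\qquad(u,y'),\qquad(f'-\ip{f'}{y'}u,\ y'+\alpha).
\]
So $|\Psi|\lesssim\eta\rho$ at these pairs. Expanding the third gives the same
bound for $\Psi(f',y')$, and then for $\Psi(f,y)$.
\end{proof}

\begin{theorem}\label{conditional}
Every reflexive space $V$ with an FDD is isomorphic to a quotient of a
reflexive space which has an FDD and very few operators.
\end{theorem}

\begin{proof}
Renorm $V$ so that the FDD is bimonotone, and construct $E$ in the conditional
case with $V_0=V$. In view of Lemma~\ref{reflexive} and Corollary~\ref{onto},
we only have to consider an operator $T$ on $E$. Choose unit vectors
$u_n\in E_n$ and functionals $\alpha_n$ vanishing on $[1,n]$, with
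$\|\alpha_n\|_*\le2$ and $\ip{u_n}{\alpha_n}=1$. Let $\beta$ be a cluster
point of $\ip{Tu_n}{\alpha_n}$, and put $S=T-\beta\,\mathrm{Id}$. If
$\rho=\rho(S)>0$, then Lemma~\ref{twobytwo}, applied to a subsequence of
$(u_n,\alpha_n)$, gives $\rho\le\rho_a(S)\le C\eta\rho$. This is impossible if
$\eta$ was chosen smaller than $1/C$. Hence $S$ is compact.
\end{proof}

In the unconditional case Lemma~\ref{twobytwo} does not compare different
levels. We link them by means of Davie's space \cite{D}. Since we need real
scalars and some details of the construction, we include the short proof.

\begin{lemma}\label{davie}
There are finite sets $\Delta_q$ and $\Lambda_q$ and a closed subspace $D$ of
$(\sum\ell_\infty(\Delta_q))_{\ell_2}$ such that the following holds for all
large $q$. For $i\in\Lambda_q$ there are $u_i\in D$, supported on
$\Delta_{q-1}\cup\Delta_q$, and $\alpha_i\in\ell_1(\Delta_q)$, with
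$\|u_i\|_\infty=\|\alpha_i\|_1=\ip{u_i}{\alpha_i}=1$. Moreover, in
$D\otimes D^*$,
\[
\frac1{|\Lambda_{q+1}|}\sum_{i\in\Lambda_{q+1}}u_i\otimes\alpha_i
-\frac1{|\Lambda_q|}\sum_{i\in\Lambda_q}u_i\otimes\alpha_i
=\frac1{|\Delta_q|}\sum_{d\in\Delta_q}\phi_d\otimes e_d ,
\]
where $e_d$ is evaluation at $d$, and $\phi_d\in D$ is supported on
$\Delta_{q-1}\cup\Delta_q\cup\Delta_{q+1}$ with
$\|\phi_d\|_\infty\le2^{-q/3}$.
\end{lemma}

\begin{proof}
Let $\Delta_q=\{-1,1\}^{3q}$, and let the $\Lambda_q$ be disjoint sets with
$2^q$ elements. For $i\in\Lambda_q\cup\Lambda_{q+1}$ let $\chi_i^q$ be a
uniformly distributed random character of $\Delta_q$ times a random sign, all
choices being independent. For $q\ge2$ and $i\in\Lambda_q$ put
$u_i=\chi_i^{q-1}+\chi_i^q$ and $\alpha_i=\chi_i^q/|\Delta_q|$. For
$d\in\Delta_q$ put
\[
\phi_d=2^{-q-1}\sum_{i\in\Lambda_{q+1}}\chi_i^q(d)u_i
-2^{-q}\sum_{i\in\Lambda_q}\chi_i^q(d)u_i .
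\]
Then $\phi_d(d)=0$, and every other value of $\phi_d$ is a Rademacher sum of
variance at most $2^{1-q}$. Such a value exceeds $2^{-q/3}$ in modulus with
probability at most $2\exp(-2^{q/3}/4)$, and for each $q$ there are $2^{O(q)}$
values to consider. The probability that the $\chi_i^q$ are not pairwise
orthogonal is at most $9\cdot2^{-q}$. By the Borel--Cantelli lemma there are
an outcome and a $q_0$ such that none of these events occurs for
$q\ge q_0-1$. Let $D$ be the closed span of the $u_i$ with $i\in\Lambda_q$,
$q\ge q_0$. For $q\ge q_0$ and $i\in\Lambda_q\cup\Lambda_{q+1}$, the
functional $\chi_i^q/|\Delta_q|$ agrees with $\alpha_i$ on $D$, since both are
the coefficient functional of $u_i$. The identity follows.
\end{proof}

\begin{theorem}\label{unconditional}
Every reflexive space $W$ with an unconditional basis is isomorphic to a
quotient of a space which has very few operators and is a subspace of a
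reflexive space with an unconditional FDD.
\end{theorem}

\begin{proof}
We may assume that the basis is $1$-unconditional. Let
$V=W\oplus_2(\sum\ell_\infty(\Delta_q))_{\ell_2}$, where $V_q$ is spanned by
the $q$th basis vector and $\ell_\infty(\Delta_q)$. Let $V_0=W\oplus D$, and
construct $U$ and $E$ in the unconditional case. Then $(U_q)$ is
$1$-unconditional and $E$ maps onto $W$.

Let $T$ be an operator on $E$. By Lemma~\ref{extension}(b) and (d),
$H=H_\emptyset$ maps $u_i$ and $\phi_d$ into $E$, with $\|Hu_i\|\le4$ and
$\|H\phi_d\|\le6\cdot2^{-q/3}$. By Lemma~\ref{davie}, the numbers
\[
\beta_q=\frac1{|\Lambda_q|}\sum_{i\in\Lambda_q}\ip{THu_i}{\alpha_i}
\]
satisfy $|\beta_{q+1}-\beta_q|\le6\cdot2^{-q/3}\|T\|$. Let $\beta$ be their
limit, put $S=T-\beta\,\mathrm{Id}$, and suppose that $\rho=\rho(S)>0$. Apply
Lemma~\ref{twobytwo} to the pairs $(Hu_i,\alpha_i)$ and average over
$i\in\Lambda_q$. For all large $a$ we obtain
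\begin{equation}\label{single}
|\ip{Sf}y|\lesssim\eta\rho\,\|f\|\,\|y\|_*\qquad
(f\in E_a,\ y\text{ supported on one level }q>a).
\end{equation}

We now pass from one level to many. Fix labels $z_1,\dots,z_n$ and weights
$b_j\ge0$ with sum $m_{c(\emptyset)}\ge1/\eta$ which are allowed in (T3) for
$h=\emptyset$. Let $a>t(z_n)$ be so large that Theorem~\ref{key} and
\eqref{single} apply and $\rho_a(S)\le2\rho$. Let $f\in E_a$ with
$\|f\|\le1$, and let $x$ be a label vanishing on $[1,a]$. By (T3) and
\eqref{copy}, there is $z\in\{z_1,\dots,z_n\}$ such that $v=P_{(z)}x$
satisfies
\begin{equation}\label{move}
|\ip{Sf}v-\eps\ip{Sf}x|\le2\eta\rho .
\end{equation}
Write $v=\sum_qe_{\gamma_q}$, where $\gamma_q$ has level $q$.

Define a source $g$ by $g(h\cat x')=f((z)\cat x')$ if $h$ begins with $z$ and
$x'$ is a prefix of $x$, and by $g=0$ elsewhere. We have
\begin{equation}\label{pathbound}
\|g\|_{\nu_f}\le1,\qquad\|\{q\}g\|\le|f(\gamma_q)|/w_x(\{q\}).
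\end{equation}
Indeed, $\ip g{\sigma IP_hy}$ is either $0$ or $\ip f{\sigma IP_{(z)}x'}$,
where $x'$ is the longest common prefix of $x$ and $y$, and $w_{x'}\le w_y$.
This gives both estimates for type (T1). In (T2), at most one label shares a
prefix with $x$. In (T3), all terms vanish on $g$ unless $h=\emptyset$, and
then only the term with $z_j=z$ survives, with a coefficient $|b_j|\le1$.

Let $B=A(\nu_f)\cup Y(z)$, and for $\Omega\subset\N$ put
$f_\Omega=H_B(\Omega g)\in E_a$. By unconditionality and
Lemma~\ref{extension}, $\|f_\Omega\|\le4$. Also, $f_\Omega(\gamma_q)$ is
$f(\gamma_q)$ for $q\in\Omega$ and $0$ otherwise. Averaging over a uniformly
distributed random set $\Omega$, we have
\[
\ip{Sf}v=\ip{S(f-f_{\N})}v
+4\,\mathbf E\ip{Sf_\Omega}{(\N\setminus\Omega)v}
+\sum_q\ip{Sf_{\{q\}}}{e_{\gamma_q}} .
\]
Theorem~\ref{key} applies to the first two terms. For the last one, we have
$\|e_{\gamma_q}\|_*\le w_x(\{q\})$ by (T1) and
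$\|f_{\{q\}}\|\le2\|\{q\}g\|$ by Lemma~\ref{extension}(b). So \eqref{single}
and \eqref{pathbound} bound it by $C\eta\rho\sum_q|f(\gamma_q)|$, and
$\sum_q|f(\gamma_q)|=\max_\sigma\ip f{\sigma v}\le1$. Together with
\eqref{move} this gives $|\ip{Sf}x|\lesssim\eta\rho$.

Approximating functionals by labels, using Lemma~\ref{reflexive} and letting
$a\to\infty$, we get $\rho\le C\eta\rho$. This is impossible if $\eta$ was
chosen smaller than $1/C$. Hence $S$ is compact.
\end{proof}

We can now answer the two questions of the introduction. Note that a reflexive
space has very few operators if and only if its dual does.

\begin{theorem}\label{final1}
For a reflexive Banach space $X$ the following conditions are equivalent.
\begin{itemize}
\item[(a)] $X$ is separable.
\item[(b)] $X$ embeds into a reflexive space with very few operators.
\item[(c)] $X$ is isomorphic to a quotient of a reflexive space with very few
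operators.
\item[(d)] $X$ embeds into a reflexive space with an FDD and very few
operators.
\item[(e)] $X$ is isomorphic to a quotient of a reflexive space with an FDD
and very few operators.
\end{itemize}
\end{theorem}

\begin{proof}
Zippin \cite{Z} proved that every separable reflexive space embeds into a
reflexive space with a basis. By duality, it is also isomorphic to a quotient
of such a space. So (a) implies (e) by Theorem~\ref{conditional}. Applying
this to $X^*$ and dualizing, we see that (a) implies (d). Clearly (d) implies
(b) and (e) implies (c). By Lindenstrauss \cite{L}, every separable subspace
of a reflexive space is contained in a separable complemented subspace. Hence
a reflexive space with very few operators is separable, and each of (b) and
(c) implies (a).
\end{proof}

\begin{corollary}
A separable Banach space which contains isomorphic copies of all reflexive
spaces with very few operators contains isomorphic copies of all separable
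Banach spaces.
\end{corollary}

\begin{proof}
By Theorem~\ref{final1} it contains all separable reflexive spaces, and
Bourgain \cite{B} proved that a separable space with this property is
universal.
\end{proof}

\begin{theorem}\label{final2}
For a separable reflexive Banach space $X$ the following conditions are
equivalent.
\begin{itemize}
\item[(a)] $X$ has the UTP.
\item[(b)] $X$ embeds into a space which has very few operators and is a
subspace of a reflexive space with an unconditional basis.
\item[(c)] $X$ is isomorphic to a quotient of a space which has very few
operators and is a subspace of a reflexive space with an unconditional basis.
\end{itemize}
\end{theorem}

\begin{proof}
We use the following results of \cite{JZ}. Among separable reflexive spaces,
the UTP passes to quotients and to duals. It is equivalent to embeddability
into a space with an unconditional basis, to embeddability into a reflexive
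space with an unconditional basis, and to being isomorphic to a quotient of a
reflexive space with an unconditional basis. In particular, each of (b) and
(c) implies (a).

If $X$ has the UTP, then Theorem~\ref{unconditional} gives a reflexive space
$E$ with very few operators which maps onto $X$ and lies in a space with an
unconditional FDD. A space with an unconditional FDD embeds into a space with
an unconditional basis \cite[Theorem 1.g.5]{LT}. So $E$ has the UTP, and (c)
follows. If we start from $X^*$ instead, then $X$ embeds into $E^*$, which has
the UTP and very few operators. This gives (b).
\end{proof}

\begin{remark}\label{complex}
Both theorems hold for complex scalars. A complex space is a complemented
subspace of the complexification of its underlying real space, and the
complexification of a real space with very few operators has very few complex
linear operators. By the theorem of Aronszajn and Smith \cite{AS}, it follows
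that every separable reflexive complex space embeds into a separable reflexive
space on which every operator has a nontrivial closed invariant subspace.
\end{remark}

\section{Example}

Here we look at one instance of Theorem~\ref{final2}, and we show that the FDD
of Theorem~\ref{final1} cannot be added to its conclusion.

Let $X$ be the $\ell_2$-sum of Tsirelson's space, its dual, and the spaces
$L_p(0,1)$ with rational $1<p<\infty$. This is a reflexive space with an
unconditional basis. By Theorem~\ref{final2} we have, up to isomorphism,
$X\subset Z\subset W$, where $W$ is reflexive with a $1$-unconditional basis
and $Z$ has very few operators. Every normalized weakly null tree in $Z$ or in
$Z^*$ has an unconditional branch, and yet every projection on $Z$ has finite
rank or finite corank.

No such $Z$ has the approximation property. The argument is essentially that
of Feder \cite{F}. Suppose that $Z$ has this property. Since $Z$ is separable
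and reflexive, there are finite rank operators $T_n$ on $Z$ which tend
strongly to the identity \cite[Section 1.e]{LT}. Let $\Pi_n$ be the partial
sum projections of $W$. The operators $\Pi_n|_Z-T_n$ define a bounded
pointwise null sequence of continuous functions on the weakly compact set
$B_Z\times B_{W^*}$. By Mazur's theorem we can choose successive convex
combinations $\Pi_n'$ and $T_n'$ of the two sequences, with the same
coefficients, such that $\|\Pi_n'|_Z-T_n'\|\le2^{-n}$. We leave gaps so wide
that some unit vector $z_n\in Z$ is supported, up to $2^{-n}$, between the
indices used in $\Pi_n'$ and those used in $\Pi_{n+1}'$.

The operator $M=\sum_{n\text{ even}}(\Pi_{n+1}'-\Pi_n')$ is diagonal with
entries in $[0,1]$. Hence
\[
T=\sum_{n\text{ even}}(T_{n+1}'-T_n')
\]
converges strongly to an operator on $Z$, and $T-M|_Z$ is compact. The
sequence $(z_n)$ is weakly null. So $Tz_n-z_n\to0$ along the even integers,
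while $Tz_n\to0$ along the odd ones. Thus $T$ is not a compact perturbation of
a scalar, a contradiction.

\begin{remark}
This explains the use of Lemma~\ref{davie}: any proof of Theorem~\ref{final2}
has to produce a space without the approximation property.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AF} S. A. Argyros and V. Felouzis, \emph{Interpolating hereditarily
indecomposable Banach spaces}, J. Amer. Math. Soc. \textbf{13} (2000),
243--294.

\bibitem{AFHORSZ} S. A. Argyros, D. Freeman, R. Haydon, E. Odell,
Th. Raikoftsalis, Th. Schlumprecht and D. Zisimopoulou, \emph{Embedding
uniformly convex spaces into spaces with very few operators}, J. Funct. Anal.
\textbf{262} (2012), 825--849.

\bibitem{AH} S. A. Argyros and R. G. Haydon, \emph{A hereditarily
indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact
problem}, Acta Math. \textbf{206} (2011), 1--54.

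\bibitem{AMa} S. A. Argyros and A. Manoussakis, \emph{An indecomposable and
unconditionally saturated Banach space}, Studia Math. \textbf{159} (2003),
1--32.

\bibitem{AMo} S. A. Argyros and P. Motakis, \emph{A reflexive hereditarily
indecomposable space with the hereditary invariant subspace property}, Proc.
London Math. Soc. \textbf{108} (2014), 1381--1416.

\bibitem{AR} S. A. Argyros and Th. Raikoftsalis, \emph{The cofinal property of
the reflexive indecomposable Banach spaces}, Ann. Inst. Fourier \textbf{62}
(2012), 1--45.

\bibitem{AS} N. Aronszajn and K. T. Smith, \emph{Invariant subspaces of
completely continuous operators}, Ann. of Math. \textbf{60} (1954), 345--350.

\bibitem{B} J. Bourgain, \emph{On separable Banach spaces, universal for all
separable reflexive spaces}, Proc. Amer. Math. Soc. \textbf{79} (1980),
241--246.

\bibitem{BD} J. Bourgain and F. Delbaen, \emph{A class of special
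$\mathcal L_\infty$ spaces}, Acta Math. \textbf{145} (1980), 155--176.

\bibitem{D} A. M. Davie, \emph{The approximation problem for Banach spaces},
Bull. London Math. Soc. \textbf{5} (1973), 261--266.

\bibitem{E} P. Enflo, \emph{A counterexample to the approximation problem in
Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

\bibitem{F} M. Feder, \emph{On subspaces of spaces with an unconditional basis
and spaces of operators}, Illinois J. Math. \textbf{24} (1980), 196--205.

\bibitem{FJ} T. Figiel and W. B. Johnson, \emph{A uniformly convex Banach
space which contains no $\ell_p$}, Compositio Math. \textbf{29} (1974),
179--190.

\bibitem{GM} W. T. Gowers and B. Maurey, \emph{The unconditional basic
sequence problem}, J. Amer. Math. Soc. \textbf{6} (1993), 851--874.

\bibitem{JZ} W. B. Johnson and B. Zheng, \emph{A characterization of subspaces
and quotients of reflexive Banach spaces with unconditional bases}, Duke Math.
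J. \textbf{141} (2008), 505--518.

\bibitem{L} J. Lindenstrauss, \emph{On nonseparable reflexive Banach spaces},
Bull. Amer. Math. Soc. \textbf{72} (1966), 967--970.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces
I: Sequence Spaces}, Springer, Berlin, 1977.

\bibitem{MPS} A. Manoussakis, A. Pelczar-Barwacz and M. \'Swi\c{e}tek,
\emph{Unconditionally saturated Banach space with the scalar-plus-compact
property}, arXiv:1609.06506.

\bibitem{MR} B. Maurey and H. P. Rosenthal, \emph{Normalized weakly null
sequence with no unconditional subsequence}, Studia Math. \textbf{61} (1977),
77--98.

\bibitem{OS} E. Odell and Th. Schlumprecht, \emph{Trees and branches in Banach
spaces}, Trans. Amer. Math. Soc. \textbf{354} (2002), 4085--4108.

\bibitem{Z} M. Zippin, \emph{Banach spaces with separable duals}, Trans. Amer.
Math. Soc. \textbf{310} (1988), 371--379.

\bibitem{Ref} \emph{Reflexive Banach space with scalar-plus-compact property},
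preprint, December 2026, arXiv:2612.20780.

\end{thebibliography}

\end{document}
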